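\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\KT}{\ensuremath{\mathsf{KT}_1}}
\newcommand{\CONGEST}{\textsf{CONGEST}}

\title{Deterministic Spanning Trees with Subquadratically Many Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a network whose vertices know the identifiers of their neighbors, a spanning tree can be built without using most of the edges: King, Kutten, and Thorup (PODC 2015) gave a randomized algorithm that sends $\Ot(n)$ messages of $O(\log n)$ bits each. They asked whether a deterministic algorithm can also use $o(m)$ messages. With polynomially many rounds, the best deterministic bound has remained $O(m+n\log n)$, which is $\Theta(n^2)$ on dense graphs.

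\medskip

We answer this question positively for dense graphs. We give a deterministic algorithm in the synchronous \KT{} \CONGEST{} model that computes a minimum spanning tree of every $n$-vertex network with $O(n^{1.99})$ messages and rounds, for identifiers from any polynomial range. Its main ingredient is a deterministic test for outgoing edges. A particular fragment of the network may fail to notice its outgoing edges, but the fragments cannot all fail at once.

\medskip

The same bound follows for leader election, broadcast, and $(\Delta+1)$-coloring.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Most global computations in a network start by building a spanning tree. Once the tree is in place, broadcast, leader election, and aggregation each take $O(n)$ messages. We study the number of messages needed to build it in the synchronous \KT{} \CONGEST{} model. The network is a graph with $n$ vertices and $m$ edges. Each vertex has an $O(\log n)$-bit identifier, initially knows the identifiers of its neighbors, and may send $O(\log n)$ bits over each incident edge in each round. We require the number of rounds to be polynomial. Without this requirement, a long string can be encoded in the time at which a single message is sent.

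The deterministic algorithm of Gallager, Humblet, and Spira~\cite{GHS83} finds a minimum spanning tree (MST) with $O(m+n\log n)$ messages. Awerbuch, Goldreich, Peleg, and Vainish~\cite{AGPV90} proved that $\Omega(m)$ messages are necessary for algorithms that only compare identifiers. They proved the same for time-bounded deterministic algorithms when the identifiers come from a very large range. Neither bound covers general algorithms with short identifiers, and King, Kutten, and Thorup~\cite{KKT15} showed that such algorithms can compute an MST with $\Ot(n)$ messages. Later work improved the running time~\cite{GP18,GK18,IKM26} and treated asynchronous networks~\cite{MK18} and symmetry breaking~\cite{PPPR21}.

All of these $o(m)$-message algorithms are randomized. Their basic step lets a connected set of vertices, called a \emph{fragment}, find an edge that leaves it. Each vertex adds up random hash values of its incident edges, and the fragment adds up the results. Internal edges cancel, and the outgoing edges are unlikely to. In effect, the fragment runs a randomized equality test on two long lists of edges, and equality is the standard example of a problem where determinism forces linear communication. The following question is from the concluding section of~\cite{KKT15}.

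\begin{quote}
\emph{Is there a \textbf{deterministic} algorithm that constructs a spanning tree with $o(m)$ messages in the \KT{} model?}
\end{quote}

\subsection{Our Contributions}

We show that deterministic algorithms can save a polynomial factor over the worst-case bound of $\Theta(n^2)$ messages, even when the tree must have minimum weight.

\begin{result}\label{res:mst}
There is a deterministic algorithm in the synchronous \KT{} \CONGEST{} model that computes a minimum spanning tree, and elects a leader, with $O(n^{1.99})$ messages and rounds on every connected $n$-vertex graph with identifiers and weights from a polynomial range.
\end{result}

The precise bound is $O(n^{2-1/90}\log^3 n)$; see Theorem~\ref{thm:mst}. So the total number of \emph{bits} sent is also $O(n^{1.99})$. To our knowledge, no deterministic polynomial-time algorithm with $o(n^2)$ messages was known for this problem, or even for constructing an arbitrary spanning tree. Result~\ref{res:mst} also shows that the deterministic $\Omega(m)$ lower bound of~\cite{AGPV90} does not extend to dense graphs with polynomial-size identifiers.

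A spanning tree lets the network agree on a good hash function. This gives a second result, for a problem where the previous subquadratic algorithm is randomized~\cite{PPPR21}.

\begin{result}\label{res:color}
In the same model, a connected graph of maximum degree $\Delta$ can be $(\Delta+1)$-colored deterministically with $O(n^{1.99})$ messages and rounds.
\end{result}

Our bounds are $o(m)$ when $m\ge n^{1.99}$; we make no claim for sparser graphs. We assume that all vertices start in the same round and know $n$ up to a constant factor. As is usual in this model, local computation is free, and ours includes exhaustive search. We have not optimized the exponent.

\subsection{Our Techniques}

We summarize the two parts of the proof here and give more intuition in Section~\ref{sec:overview}.

\paragraph{Detecting outgoing edges.}
We design a test with a collective guarantee: whenever some edge joins two fragments, \emph{at least one} fragment raises an alarm and can then find one of its own outgoing edges. Small cuts are handled by an algebraic sketch. For large cuts we prove an identity that splits the size of a cut into one term per vertex. Each term is determined by a few counts and by a few sums that, between them, read only $n^{1-\Omega(1)}$ bits of the description of the cut. A vertex can therefore choose a short list of neighbors that estimates its term for \emph{every} cut at once.

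\paragraph{From detection to spanning trees.}
We first let every vertex use its $n^{89/90}$ lightest edges. This leaves only about $n^{1/90}$ fragments, so we can afford to merge them one pair at a time. Outgoing edges are located by binary search, as in~\cite{KKT15}, except that our search follows an approximately known seminorm instead of a parity.

\subsection{Recent Related Work}

The closest recent work is on deterministic graph sketching, where each vertex sends a single message to a referee. Holm and Lolck~\cite{HL26} showed that $n/3+O(\log n)$ bits per vertex determine the connected components, improving on the trivial $n/2$. Their referee learns that two sets are joined without learning a joining edge, and our test has the same feature. Robinson and Tan~\cite{RT26} proved an $\Omega(n^{1/3})$ lower bound in that model. Parter and Tzalik~\cite{PT26} gave deterministic connectivity oracles of subquadratic size for graphs under edge failures; these oracles are built with access to the whole graph. In \KT{} \CONGEST{} itself, the latest time--message trade-offs for MST are due to Izumi, Kitamura, and Masuzawa~\cite{IKM26}, and are randomized.

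\subsection{Further Related Work}

Elkin~\cite{Elk20} gave a deterministic MST algorithm with near-optimal time and $\Ot(m)$ messages. If messages may be arbitrarily long, then $\Ot(n)$ of them suffice deterministically in \KT{} networks; see~\cite{DPRS24}.

Several of our tools have earlier sources. Cancellation of internal edges is the idea behind the sketches of Ahn, Guha, and McGregor~\cite{AGM12} and the algorithm of~\cite{KKT15}. Error-correcting codes were used to recover small cuts in~\cite{HKTZZ19,IEWM23}, and Lemma~\ref{lem:sparse} is a variant of that idea. Our samples are $\varepsilon$-approximations~\cite{VC71}, and we measure error in a version of the cut norm~\cite{FK99}. Lemma~\ref{lem:interp} is the dual form of the $\ell_1$ isometry property of lossless expanders~\cite{BGIKS08}; see also~\cite{BMRV02}. The linear maps of Lemma~\ref{lem:maps} are a relaxed form of intersecting codes~\cite{CL85}. The way we rearrange vertex pairs is similar in spirit to the use of induced matchings for communication in~\cite{AMS13}. Starting from the lightest edges at each vertex follows~\cite{LPPP05}.

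\section{High-Level Overview}\label{sec:overview}

This section is informal. We suppress logarithmic factors and pretend that the identifiers are the binary strings of length $\log n$. Let $D=n^{1/45}$. In one test, each vertex will send about $s=n/D$ words.

\subsection{Detecting Outgoing Edges}

\paragraph{Small cuts.}
Split the identifiers into $s$ buckets. For each bucket, consider the vertices that are joined to it by an edge leaving the fragment. If there are between $1$ and $s$ such vertices, then $s$ power sums reveal that there are any. A fragment obtains all $s^2$ of these sums from $O(s)$ words per vertex. With a few different bucketings, this detects every nonempty cut with at most about $s^2=n^2/D^2$ edges. It remains to detect cuts that contain at least a $1/D^2$ fraction of all pairs, and for these an additive estimate is enough.

\paragraph{Why sampling alone fails.}
Let $\varphi$ and $\psi$ be the indicator functions of the two sides of a cut. The size of the cut is the sum of $\varphi(x)\psi(y)$ over ordered adjacent pairs $(x,y)$. A vertex $x$ could try to represent its neighborhood by a sample of $s$ neighbors. But its share of the sum depends on all $n$ values of $\psi$, and no fixed sample is accurate for every $\psi$.

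\paragraph{Rewriting the sum.}
We use the fact that the pair $(x,y)$ is known both to $x$ and to $y$. Arrange the pairs in a matrix. Partition each row into groups of size $D$, and let the vertex of that row report how many edges each group contains. Do the same for columns. These counts evaluate, exactly, every weight function that is constant on row groups or constant on column groups.

Modulo such functions, the weight of one pair can be traded for the weights of other pairs. We make one such trade along rows and one along columns. As a result, $\varphi(x)\psi(y)$ is replaced by about $D^2$ terms $\varphi(x')\psi(y')$, where
\[
x'=x+\tau*y,\qquad y'=y+\sigma*x'.
\]
Here $\sigma$ and $\tau$ are codewords, $*$ is the coordinatewise product, and addition is modulo $2$. On a coordinate where $\tau$ is $0$, the string $x'$ agrees with $x$. On a coordinate where both codewords are $1$, we get $y'=y+(x+y)=x$. For random codewords these cases cover a half and a quarter of the coordinates. So when $x$ is fixed and $y$ varies, $x'$ takes about $n^{1/2}$ values and $y'$ takes about $n^{3/4}$ values. Each new term thus reads far fewer than $s$ values of $\varphi$ and $\psi$, and a single sample of $s$ neighbors is accurate for all cuts. The accuracy is good enough to absorb the factor $D^2$.

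\paragraph{Who raises the alarm.}
We have written the size of a cut as a sum of one term per vertex, and hence of one term per fragment. Suppose that $\varphi$ or $\psi$ vanishes on a fragment $Z$. Then the internal edges of $Z$ contribute exactly zero to its term. So $Z$ examines all such pairs $(\varphi,\psi)$, and raises an alarm if any of them gives a large term. Now let $S$ be a fragment with many outgoing edges, and take the indicators of $S$ and of its complement. Every fragment examines this pair, although none needs to know $S$. The terms add up to the size of the cut, so one of them is large. The fragment that raises the alarm need not be $S$.

\subsection{From Detection to Spanning Trees}

One test costs about $n^2/D$ messages and may produce only one merge. We therefore begin by grouping the high-degree vertices into $k=\sqrt D$ clusters, at a cost of $n^2/k$ messages. Then $k$ tests also cost $n^2/k$. The data of a vertex travels only two hops, to the center of its cluster. The center compresses what it receives before sending it further. For the MST, all but $k$ of the steps of the greedy algorithm in a fragment can be decided from the lightest edges. Each remaining step is a binary search over weights.

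\section{Preliminaries}\label{sec:prelim}

\paragraph{Model.}
The network $G=(V,E)$ is a simple connected graph on $n$ vertices. We identify vertices with their identifiers, so $V\subseteq[N]=\{1,\dots,N\}$, where $N\le n^{c}$ for a constant $c$. Each edge has a weight in $[n^c]$, known to its endpoints. All vertices know $n$ and $N$ and start in the same round. A \emph{word} is $O(\log n)$ bits, and a message holds one word. We assume that $n$ exceeds a constant depending on $c$; otherwise the algorithm of~\cite{GHS83} suffices.

The \emph{key} of an edge is the concatenation of its weight, its smaller endpoint, and its larger endpoint. It is an integer of $L=O(\log n)$ bits. Keys are distinct, and we compare edges by key.

\paragraph{Notation.}
Logarithms are in base $2$. For a graph $H$, we write $\Gamma_H(u)$ for the set of neighbors of $u$, and $\vol_H(Z)=\sum_{u\in Z}|\Gamma_H(u)|$. An edge with exactly one endpoint in $Z$ is an \emph{outgoing} edge of $Z$. For an interval $J$, the graph $H_J$ consists of the edges of $H$ with keys in $J$.

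\paragraph{Parameters.}
Let $R$ be the smallest power of two that is at least $256n$. Set
\[
r=\Big\lfloor \frac{\log R}{45}\Big\rfloor,\qquad \ell=\log R-r,\qquad D=2^r,\qquad s=2^\ell,\qquad t=\lceil\log N\rceil+2,\qquad \delta=n^{-1/20}.
\]
Thus $R=Ds$, $D=\Theta(n^{1/45})$, and $s=\Theta(n^{44/45})$. Fix a prime $P$ with $N<P\le 2N$. Whenever we show that an object exists, the vertices use the lexicographically first such object, found by exhaustive search. In particular, they agree without communication on all objects that depend only on $n$ and $N$.

\medskip

We use three standard facts.

\begin{proposition}[\cite{GHS83}]\label{prop:ghs}
Suppose every vertex knows its incident edges in a subgraph with $m'$ edges. A minimum spanning forest of this subgraph, with every tree rooted, can be computed deterministically with $O(m'+n\log n)$ messages in $O(n\log n)$ rounds.
\end{proposition}

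\begin{proposition}\label{prop:sample}
Let $Y$ be a nonempty finite multiset and let $\mathcal F_1,\dots,\mathcal F_p$ be finite families of functions from $Y$ to $[-1,1]$. For every $q\ge1$ there are $y_1,\dots,y_q\in Y$ such that, for all $i\in[p]$ and $\theta\in\mathcal F_i$,
\[
\Big|\sum_{y\in Y}\theta(y)-\frac{|Y|}{q}\sum_{j=1}^q\theta(y_j)\Big|\le |Y|\sqrt{\frac{2\ln(4p|\mathcal F_i|)}{q}} .
\]
\end{proposition}
\begin{proof}
Choose the $y_j$ independently and uniformly. By Hoeffding's inequality, the bound fails for a given $\theta\in\mathcal F_i$ with probability at most $1/(2p|\mathcal F_i|)$. Take a union bound.
\end{proof}

\begin{proposition}\label{prop:hash}
If $M\ge256z$, there are functions $h_1,\dots,h_t:[N]\to[M]$ such that every $X\subseteq[N]$ with $|X|\le z$ satisfies $\sum_{j}|h_j(X)|\ge\frac34\,t|X|$.
\end{proposition}
\begin{proof}
Choose the functions at random, fix $X$, and reveal the $t|X|$ values $h_j(x)$ one at a time. Whatever the past, a value repeats an earlier value of the same function with probability at most $2^{-8}$. So at least $t|X|/4$ repeats occur with probability at most $2^{t|X|}\cdot2^{-2t|X|}=2^{-t|X|}$. The sum of this over all nonempty $X$ is at most $\sum_{i\ge1}N^i2^{-ti}\le1/3$.
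\end{proof}

\section{The Test for Outgoing Edges}\label{sec:test}

In this section $H$ is an arbitrary subgraph of $G$ on the vertex set $V$. We first treat small cuts. We then prove the identity that handles large cuts, and finally combine the two into a single test.

\subsection{Small Cuts}

Let $\pi_1,\dots,\pi_t:[N]\to[256s]$ be given by Proposition~\ref{prop:hash} with $z=s$. A \emph{bucket} is a pair $(j,b)\in[t]\times[256s]$. For each bucket and each $e\in\{0,\dots,s-1\}$, define the element of $\F_P$
\[
\alpha_{j,b,e}(u,v)=\mathbf 1[\pi_j(v)=b]\cdot u^e-\mathbf 1[\pi_j(u)=b]\cdot v^e .
\]
For $Z\subseteq V$, let $\alpha_H(Z)$ be the vector with coordinates $\sum_{u\in Z}\sum_{v\in\Gamma_H(u)}\alpha_{j,b,e}(u,v)$.

\begin{lemma}\label{lem:sparse}
If $Z$ has no outgoing edge in $H$, then $\alpha_H(Z)=0$. If it has at least one and at most $s^2/4$ outgoing edges, then $\alpha_H(Z)\ne0$.
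\end{lemma}
\begin{proof}
Each $\alpha_{j,b,e}$ is antisymmetric, so the edges inside $Z$ contribute zero. This proves the first claim.

Fix a bucket $(j,b)$. For $w\in V$, let $z_w$ be the number of outgoing edges of $Z$ that join $w$ to a vertex $v$ with $\pi_j(v)=b$. Coordinate $(j,b,e)$ of $\alpha_H(Z)$ equals
\[
\sum_{w\in Z}z_w w^e-\sum_{w\notin Z}z_w w^e .
\]
Call the number of vertices $w$ with $z_w\neq0$ the \emph{load} of the bucket. We have $0\le z_w<P$, and identifiers are distinct modulo $P$. Since Vandermonde matrices are invertible, a bucket with load between $1$ and $s$ yields a nonzero coordinate.

Now suppose that $Z$ has $K\ge1$ outgoing edges and $\alpha_H(Z)=0$. Then every load is zero or greater than $s$. Let $X$ be the set of endpoints of the outgoing edges. For $v\in X$, each bucket $(j,\pi_j(v))$ has nonzero load, and hence load greater than $s$. In particular $|X|>s$. For fixed $j$ the loads add up to at most $2K$, so $|\pi_j(X)|<2K/s$. Applying Proposition~\ref{prop:hash} to $s$ elements of $X$ gives $\frac34ts<2Kt/s$. Therefore $K>3s^2/8>s^2/4$.
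\end{proof}

\subsection{A Splitting Identity}

Let $\Omega=\F_2^\ell\times\F_2^r$, a set of $R$ \emph{positions}. For $x\in\Omega$, let $x^\circ\in\F_2^\ell$ be its first component. We write $*$ for the coordinatewise product and $|\cdot|$ for the Hamming weight. Given linear maps $\sigma,\tau:\F_2^r\to\F_2^\ell$ and $a,b\in\F_2^r$, put
\[
\nu_{ab}=2^{|\tau(b)|}+R\cdot2^{-|\sigma(a)*\tau(b)|}.
\]

\begin{lemma}\label{lem:maps}
There are linear maps $\sigma,\tau$ with $\sum_{a\neq0}\sum_{b\ne0}\sqrt{\nu_{ab}}\le 2D^2\sqrt R\cdot2^{-0.109\,\ell}$.
\end{lemma}
\begin{proof}
Choose the two maps independently and uniformly. For nonzero $a$ and $b$, the vectors $\sigma(a)$ and $\tau(b)$ are independent and uniform. Using $2^\ell\le R$,
\[
\mathbb E\sqrt{\nu_{ab}}\le\Big(\frac{1+\sqrt2}{2}\Big)^{\ell}+\sqrt R\,\Big(\frac{3+2^{-1/2}}{4}\Big)^{\ell}
\le\sqrt R\,\big(0.854^{\ell}+0.927^{\ell}\big)\le2\sqrt R\cdot2^{-0.109\,\ell}.
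\]
Some choice of maps makes the sum at most its expectation.
\end{proof}

Fix such maps. For $a,b\in\F_2^r$ and $x,y\in\Omega$, define the elements of $\Omega$
\[
S_a(x)=(\sigma(a)*x^\circ,\;a),\qquad T_b(y)=(\tau(b)*y^\circ,\;b).
\]
The maps $a\mapsto S_a(x)$ and $b\mapsto T_b(y)$ are linear and injective. Their images, denoted $U_x$ and $U'_y$, are subspaces of size $D$. Each has exactly $s$ cosets in $\Omega$.

\begin{definition}\label{def:ABC}
For $\varphi,\psi:\Omega\to[-1,1]$, let
\[
W_{ab}^{\varphi,\psi}(x,y)=\varphi\big(x+T_b(y)\big)\cdot\psi\big(y+S_a(x+T_b(y))\big),
\]
and define three functions on $\Omega\times\Omega$ by
\[
A^{\varphi,\psi}=\sum_{a}W^{\varphi,\psi}_{a0},\qquad
B^{\varphi,\psi}=-\sum_{a\ne0}\sum_{b}W^{\varphi,\psi}_{ab},\qquad
C^{\varphi,\psi}=\sum_{a\ne0}\sum_{b\ne0}W^{\varphi,\psi}_{ab}.
\]
\end{definition}

The next lemma is the core of the paper.

\begin{lemma}\label{lem:split}
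The following hold.
\begin{enumerate}[label=(\roman*)]
\item $\varphi(x)\psi(y)=A^{\varphi,\psi}(x,y)+B^{\varphi,\psi}(x,y)+C^{\varphi,\psi}(x,y)$ for all $x,y\in\Omega$.
\item For fixed $x$, the value $A^{\varphi,\psi}(x,y)$ depends only on the coset $y+U_x$. For fixed $y$, the value $B^{\varphi,\psi}(x,y)$ depends only on the coset $x+U'_y$.
\item Fix $x$, $a$, and $b$. As $\varphi,\psi$ range over $\{-1,1\}^\Omega$, there are at most $2^{\nu_{ab}}$ distinct functions $y\mapsto W_{ab}^{\varphi,\psi}(x,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $B+C=-\sum_{a\neq0}W_{a0}$. Hence $A+B+C=W_{00}$, and $W_{00}(x,y)=\varphi(x)\psi(y)$.

(ii) This is visible from the formulas
\[
A(x,y)=\varphi(x)\sum_{y'\in y+U_x}\psi(y'),\qquad
B(x,y)=-\sum_{x'\in x+U'_y}\varphi(x')\sum_{a\ne0}\psi\big(y+S_a(x')\big).
\]

(iii) As $y$ varies, the argument $x+T_b(y)$ of $\varphi$ takes at most $2^{|\tau(b)|}$ values. The first component of the argument of $\psi$ is
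\[
y^\circ+\sigma(a)*\tau(b)*y^\circ+\sigma(a)*x^\circ .
\]
On every coordinate where $\sigma(a)*\tau(b)$ is $1$, this vector equals $x^\circ$. So the argument of $\psi$ takes at most $R\cdot2^{-|\sigma(a)*\tau(b)|}$ values. The function is therefore determined by the values of $\varphi$ and $\psi$ at a fixed list of at most $\nu_{ab}$ positions.
\end{proof}

\subsection{From Positions to Identifiers}

There are many more identifiers than positions, and no fixed map is injective on every possible vertex set. We use several maps together. Let $h_1,\dots,h_t:[N]\to\Omega$ be given by Proposition~\ref{prop:hash} with $z=n$ and $M=R$. A \emph{table} is a tuple $f=(f_1,\dots,f_t)$ of functions $f_j:\Omega\to[-1,1]$. It represents the function on identifiers
\[
\bar f(u)=\frac1t\sum_{j=1}^tf_j(h_j(u)).
\]

\begin{lemma}\label{lem:interp}
For every $\xi:V\to[-\frac12,\frac12]$ there is a table $f$ with $\bar f=\xi$ on $V$.
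\end{lemma}
\begin{proof}
The restrictions to $V$ of the functions $\bar f$ form a compact convex set. By the separating hyperplane theorem, it suffices to show for every $z\in\mathbb R^V$ that $\max_f\sum_{u\in V}z_u\bar f(u)\ge\frac12\|z\|_1$. This maximum equals
\begin{equation}\label{eq:dual}
\frac1t\sum_{j=1}^t\sum_{x\in\Omega}\Big|\sum_{u\in V:\,h_j(u)=x}z_u\Big| .
\end{equation}
Order $V$ by nonincreasing $|z_u|$. Call $(u,j)$ a \emph{repeat} if an earlier vertex has the same value under $h_j$. By Proposition~\ref{prop:hash}, the first $i$ vertices have at most $ti/4$ repeats, for every $i$. Summation by parts shows that the sum of $|z_u|$ over all repeats $(u,j)$ is at most $\frac t4\|z\|_1$. In~\eqref{eq:dual}, each nonempty inner sum has absolute value at least that of its first term minus those of its repeats. So~\eqref{eq:dual} is at least $\frac1t\big(t\|z\|_1-2\cdot\frac t4\|z\|_1\big)=\frac12\|z\|_1$.
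\end{proof}

We now divide the weight of an edge between its endpoints. For tables $f,g$ and identifiers $u,v$, let
\begin{equation}\label{eq:lambda}
\lambda^{f,g}(u,v)=\frac1{t^2}\sum_{i,j\in[t]}\Big(A^{f_i,g_j}\big(h_i(u),h_j(v)\big)+B^{f_i,g_j}\big(h_i(v),h_j(u)\big)+C^{f_i,g_j}\big(h_i(u),h_j(v)\big)\Big).
\end{equation}
Note that $u$ and $v$ are exchanged in the middle term. Lemma~\ref{lem:split}(i) gives
\begin{equation}\label{eq:pair}
\lambda^{f,g}(u,v)+\lambda^{f,g}(v,u)=\bar f(u)\bar g(v)+\bar f(v)\bar g(u).
\end{equation}
For $Z\subseteq V$, define the bilinear form
\[
\Lambda_{H,Z}(f,g)=\sum_{u\in Z}\sum_{v\in\Gamma_H(u)}\lambda^{f,g}(u,v).
\]

\subsection{Sketches and Summaries}

\begin{lemma}\label{lem:summary}
Each vertex $u$ can compute a \emph{sketch} of $O(s\log^2n)$ words from $u$ and $\Gamma_H(u)$, with the following property. From the sketches of the vertices of any set $Y\subseteq V$, one can compute a \emph{summary} of $O(s^2\log n)$ words that determines $Y$, $\vol_H(Y)$, $\alpha_H(Y)$, and a bilinear form $\widehat\Lambda_{H,Y}$ such that, for all tables $f,g$,
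\begin{equation}\label{eq:approx}
\big|\widehat\Lambda_{H,Y}(f,g)-\Lambda_{H,Y}(f,g)\big|\le\delta\cdot\vol_H(Y).
\end{equation}
\end{lemma}
\begin{proof}
Write $X=\Gamma_H(u)$. The sketch of $u$ contains $u$ and $|X|$. If $X\neq\emptyset$, it also contains the following.
\begin{enumerate}[label=(\alph*)]
\item For each bucket $(j,b)$, the number of $v\in X$ with $\pi_j(v)=b$. For each $e<s$, the sum $\sum_{v\in X}v^e$ in $\F_P$.
\item For all $i,j\in[t]$ and each coset of $U_{h_i(u)}$, the number of $v\in X$ with $h_j(v)$ in that coset. Likewise, for each coset of $U'_{h_j(u)}$, the number of $v\in X$ with $h_i(v)$ in that coset.
\item A sample $v_1,\dots,v_s\in X$ given by Proposition~\ref{prop:sample}. We use one family for each $i,j\in[t]$ and nonzero $a,b\in\F_2^r$. It consists of the functions $v\mapsto W_{ab}^{\varphi,\psi}(h_i(u),h_j(v))$ with $\varphi,\psi\in\{-1,1\}^\Omega$.
\end{enumerate}
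This is $O(t^2s)$ words. Part (a) determines $\alpha_H(\{u\})$, and so the sketches determine the vector $\alpha_H(Y)$, which has $O(ts^2)$ coordinates.

\paragraph{The error of one sketch.}
Sum~\eqref{eq:lambda} over $v\in X$. By Lemma~\ref{lem:split}(ii), part (b) determines the $A$-terms and the $B$-terms exactly, for all $f,g$. Replace the sum of the $C$-terms by $|X|/s$ times their sum over the sample, and call the resulting estimate $E_u(f,g)$.

The error is bilinear in $(f,g)$, so its absolute value is maximized by tables with entries in $\{-1,1\}$. There are at most $t^2D^2$ families, and by Lemma~\ref{lem:split}(iii) the one indexed by $(i,j,a,b)$ has size at most $2^{\nu_{ab}}$. Since $\nu_{ab}\ge1$, Proposition~\ref{prop:sample} and Lemma~\ref{lem:maps} give
\begin{align*}
\big|E_u(f,g)-\Lambda_{H,\{u\}}(f,g)\big|
&\le|X|\sum_{a,b\ne0}\sqrt{\frac{2\ln(4t^2D^2\,2^{\nu_{ab}})}{s}}
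\le|X|\cdot O(\sqrt{\log n})\sum_{a,b\ne0}\sqrt{\frac{\nu_{ab}}s}\\
&\le|X|\cdot O(\sqrt{\log n})\cdot D^{5/2}\,2^{-0.109\,\ell}\le\frac\delta2\,|X| .
\end{align*}
The last step holds because $D^{5/2}\,2^{-0.109\,\ell}=O(n^{1/18-0.109\cdot44/45})=O(n^{-0.051})$.

\paragraph{Compressing the sum.}
Call an expression $\pm f_i(x)g_j(y)$ a \emph{monomial}; it is described by one word. The functions $A$, $B$, and $C$ are sums of $D$, $D(D-1)$, and $(D-1)^2$ monomials, respectively, which is at most $2D^2$ in total. Hence $t^2s\cdot E_u$ is a sum of at most $2D^2t^2s|X|$ monomials, counted with multiplicity. This list can be written down from the sketch of $u$, by choosing a representative in each coset.

Let $\mathcal M$ be the multiset of these monomials over all $u\in Y$. If it is empty, set $\widehat\Lambda_{H,Y}=0$. Otherwise, each of the $2^{2tR}$ pairs of $\{-1,1\}$-valued tables defines a function from $\mathcal M$ to $\{-1,1\}$. Apply Proposition~\ref{prop:sample} to this single family with $q=s^2$. Let $\widehat\Lambda_{H,Y}$ be the sum of the sampled monomials, multiplied by $|\mathcal M|/(t^2s^3)$. By bilinearity, for all tables $f,g$,
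\[
\Big|\widehat\Lambda_{H,Y}(f,g)-\sum_{u\in Y}E_u(f,g)\Big|\le\frac{|\mathcal M|}{t^2s}\cdot O\Big(\frac{\sqrt{tR}}{s}\Big)
\le O\Big(\frac{D^2\sqrt{tR}}{s}\Big)\vol_H(Y)\le\frac\delta2\,\vol_H(Y).
\]
Adding the two errors gives~\eqref{eq:approx}. The summary consists of $Y$, $\vol_H(Y)$, $\alpha_H(Y)$, $|\mathcal M|$, and the $s^2$ sampled monomials.
\end{proof}

All the quantities in Lemma~\ref{lem:summary} add over disjoint sets. So if $Z$ is partitioned into pieces, the summaries of the pieces determine $Z$, $\vol_H(Z)$, $\alpha_H(Z)$, and a form $\widehat\Lambda_{H,Z}$ that satisfies~\eqref{eq:approx}. We call such a collection a \emph{report} on $Z$ in $H$. The statements below hold for every choice of pieces.

\subsection{Alarms}

\begin{definition}\label{def:alarm}
A pair of tables $(f,g)$ is \emph{null on $Z$} if $\bar f$ vanishes on all of $Z$ or $\bar g$ vanishes on all of $Z$. Let
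\[
\mu_H(Z)=\max_{(f,g)\text{ null on }Z}\big|\Lambda_{H,Z}(f,g)\big|,
\]
and define $\widehat\mu_H(Z)$ in the same way from $\widehat\Lambda_{H,Z}$. Put $\eta=(2L+2)\delta$. A report on $Z$ in $H$ \emph{raises an alarm} if $\alpha_H(Z)\ne0$ or $\widehat\mu_H(Z)>\eta\cdot\vol_H(Z)$.
\end{definition}

Whether a report raises an alarm can be computed from the report alone. By~\eqref{eq:approx},
\begin{equation}\label{eq:mu}
|\widehat\mu_H(Z)-\mu_H(Z)|\le\delta\cdot\vol_H(Z).
\end{equation}

The following is our main technical theorem.

\begin{theorem}\label{thm:alarm}
Let $Z_1,\dots,Z_p\subseteq V$ be disjoint sets that together contain every non-isolated vertex of $H$, and take a report on each.
\begin{enumerate}[label=(\roman*)]
\item If $Z_i$ has no outgoing edge in $H$, then $\mu_H(Z_i)=0$ and its report raises no alarm.
\item If some $Z_i$ has an outgoing edge in $H$, then at least one of the $p$ reports raises an alarm.
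\end{enumerate}
\end{theorem}
\begin{proof}
(i) Lemma~\ref{lem:sparse} gives $\alpha_H(Z_i)=0$. If $(f,g)$ is null on $Z_i$, then the right side of~\eqref{eq:pair} is zero for every edge inside $Z_i$. No other edges touch $Z_i$, so $\mu_H(Z_i)=0$. By~\eqref{eq:mu}, there is no alarm.

(ii) Let $S=Z_i$ have $K\ge1$ outgoing edges. If $K\le s^2/4$, its own report raises an alarm by Lemma~\ref{lem:sparse}. So assume $K>s^2/4$. By Lemma~\ref{lem:interp}, there are tables with $\bar f=\frac12\mathbf 1_S$ and $\bar g=\frac12\mathbf 1_{V\setminus S}$ on $V$. The pair $(f,g)$ is null on every $Z_j$: the function $\bar g$ vanishes on $S$, and $\bar f$ vanishes on the other sets. Summing~\eqref{eq:pair} over all edges of $H$,
\[
\sum_{j=1}^p\Lambda_{H,Z_j}(f,g)=\frac K4>\frac{s^2}{16}\ge(\eta+\delta)\,n^2\ge(\eta+\delta)\sum_{j=1}^p\vol_H(Z_j).
\]
Here we used $s^2/n^2=\Theta(n^{-2/45})$, $\eta+\delta=O(n^{-1/20}\log n)$, and $1/20>2/45$. Hence some $j$ has $\mu_H(Z_j)>(\eta+\delta)\vol_H(Z_j)$. By~\eqref{eq:mu}, the report on $Z_j$ raises an alarm.
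\end{proof}

A set that raises an alarm can find an outgoing edge with no help from the other sets.

\begin{lemma}\label{lem:search}
Suppose a report on $Z$ in $H$ raises an alarm. Then an outgoing edge of $Z$ in $H$ can be determined from $2L$ further reports on $Z$, in graphs $H_J$ for adaptively chosen intervals $J$.
\end{lemma}
\begin{proof}
Start with the interval of all $2^L$ keys. In each of $L$ steps, split the current interval $J$ into halves $J'$ and $J''$, obtain a report for each half, and keep one of them. For fixed $Z$, the quantities $\alpha$, $\Lambda$, and $\vol$ in $H_J$ are the sums of those in $H_{J'}$ and $H_{J''}$.

If $\alpha_H(Z)\ne0$, always keep a half where $\alpha$ is nonzero.

Otherwise $\widehat\mu_H(Z)>\eta\vol_H(Z)$, and~\eqref{eq:mu} forces $\vol_H(Z)>0$. For an interval with positive volume, let $\rho(J)=\mu_{H_J}(Z)/\vol_{H_J}(Z)$. A report gives $\rho(J)$ to within $\delta$, so initially $\rho>\eta-\delta=(2L+1)\delta$. The set of null pairs does not depend on $J$, and therefore
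\[
\mu_{H_J}(Z)\le\mu_{H_{J'}}(Z)+\mu_{H_{J''}}(Z).
\]
A half with volume zero has $\mu=0$. It follows that some half has positive volume and ratio at least $\rho(J)$. Among the halves of positive volume, keep the one with the larger estimated ratio. This lowers $\rho$ by at most $2\delta$, so $\rho$ is still positive after $L$ steps.

In either case we end with an interval $J$ that consists of one key, and with $\alpha_{H_J}(Z)\ne0$ or $\mu_{H_J}(Z)>0$. By Lemma~\ref{lem:sparse} and Theorem~\ref{thm:alarm}(i), $Z$ has an outgoing edge in $H_J$. The key names this edge.
\end{proof}

\section{The Algorithms}\label{sec:alg}

We now prove the following formal version of Result~\ref{res:mst}.

\begin{theorem}\label{thm:mst}
There is a deterministic \KT{} \CONGEST{} algorithm that computes a rooted minimum spanning tree of $G$ with $O(n^{2-1/90}\log^3n)$ messages and rounds. At the end, every vertex knows its parent and its children.
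\end{theorem}

The root serves as a leader, and a broadcast along the tree takes $n-1$ further messages. Throughout this section, let
\[
k=\lceil n^{1/90}\rceil,\qquad d=\lceil n^{89/90}\rceil .
\]
Every step is allotted a fixed number of rounds, equal to our bound on its running time. This keeps different parts of the network synchronized.

\subsection{Clusters}

Every vertex \emph{selects} its $d$ lightest edges, or all of its edges if it has fewer, and sends a message over each. Let $F$ be the set of edges selected by at least one endpoint, so $|F|\le nd$. The remaining edges are \emph{residual}, and from now on $H=(V,E\setminus F)$. Every vertex knows which of its edges are residual. Call a vertex \emph{heavy} if its degree in $G$ exceeds $d$. Both endpoints of a residual edge are heavy.

\begin{lemma}\label{lem:clusters}
With $O(nd)$ messages and $O(n\log n)$ rounds, the network can compute fewer than $k$ vertex-disjoint rooted trees, called \emph{clusters}, that use only edges of $F$, have depth at most $2$, and contain every heavy vertex.
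\end{lemma}
\begin{proof}
Compute a spanning forest of $(V,F)$ by Proposition~\ref{prop:ghs}. In each tree, pass a token along a depth-first traversal. When the token first reaches a heavy vertex $u$, this vertex queries the other endpoints of the $d$ edges it selected. If $u$ and these $d$ vertices are all unclaimed, then $u$ becomes a \emph{center}: it claims all $d+1$ of them and makes the $d$ neighbors its children. The queried vertices lie in the same component of $(V,F)$ as $u$, so different tokens do not interfere.

A heavy vertex that is still unclaimed after the traversal saw a claimed neighbor on its turn. It becomes a child of that neighbor. The resulting trees are disjoint and have depth at most $2$. Each has more than $d$ vertices, so there are fewer than $n/d\le k$ of them.
\end{proof}

\subsection{A Spanning Tree Algorithm}

We maintain a set of residual edges called \emph{links}, initially empty. A \emph{fragment} is the vertex set of a connected component of the graph formed by the clusters and the links. Fragments are unions of clusters, and together they contain all non-isolated vertices of $H$.

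Suppose a fragment $Z$ has a rooted spanning tree. Its root can \emph{inspect} an interval $J$ as follows. It broadcasts $J$ in the fragment. Every vertex computes its sketch for $H_J$ and sends it to its center along the cluster tree. Every center computes the summary of its cluster and sends it to the root along the tree of the fragment. The root then holds a report on $Z$ in $H_J$.

\begin{algorithm}[Closing the fragments]\label{alg:st}
Repeat the following phase $k$ times, in all fragments in parallel.
\begin{enumerate}[label=(\roman*)]
\item Compute a rooted spanning tree of each fragment, by applying Proposition~\ref{prop:ghs} to the cluster edges and the links.
\item Each root inspects the interval of all keys.
\item If its report raises an alarm, the root finds an outgoing residual edge by Lemma~\ref{lem:search} and broadcasts it in the fragment. The endpoint in the fragment informs the other endpoint, and the edge becomes a link.
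\end{enumerate}
After the last phase, run step (i) once more.
\end{algorithm}

\begin{lemma}\label{lem:closed}
Throughout Algorithm~\ref{alg:st} there are fewer than $2k$ links, and every fragment tree has depth $O(k)$. At the end, no fragment has an outgoing residual edge.
\end{lemma}
\begin{proof}
Every new link joins two different fragments. If $p$ fragments add a link in some phase, then each of them merges with at least one other fragment, and the number of fragments drops by at least $p/2$. There are fewer than $k$ fragments at the start, so fewer than $2k$ links are ever added. A simple path in a fragment tree is cut by its links into at most $2k$ pieces. Each piece lies in one cluster and so has at most $4$ edges. This bounds the depth.

If some fragment has an outgoing residual edge at the start of a phase, then by Theorem~\ref{thm:alarm}(ii) some report raises an alarm, and the number of fragments drops. This can happen in fewer than $k$ phases. Once no fragment has an outgoing residual edge, nothing changes, by Theorem~\ref{thm:alarm}(i).
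\end{proof}

\begin{lemma}\label{lem:cost}
One inspection in every fragment takes $O(n^{2-2/90}\log^2n)$ messages and rounds in total. Algorithm~\ref{alg:st} takes $O(n^{2-1/90}\log^3n)$ messages and rounds.
\end{lemma}
\begin{proof}
The broadcasts take $O(n)$ messages. At most $n$ sketches travel at most two hops each, and fewer than $k$ summaries travel $O(k)$ hops each. By Lemma~\ref{lem:summary}, the number of messages is
\[
O(ns\log^2n+k^2s^2\log n)=O(n^{2-2/90}\log^2n).
\]
Words are forwarded along fixed routes, and some word moves in every round until all are delivered. So the same bound holds for the number of rounds. A phase consists of at most $2L+1$ inspections per fragment and $O(n\log n)$ other messages and rounds. There are $k$ phases.
\end{proof}

By Lemma~\ref{lem:closed}, the endpoints of every residual edge are connected through cluster edges and links. Hence $F$ and the links form a connected spanning subgraph of $G$ with $O(nd)$ edges. Applying Proposition~\ref{prop:ghs} to it already gives a spanning tree and a leader.

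\subsection{A Minimum Spanning Tree Algorithm}

For a final fragment $Z$, let $G_Z$ be the graph formed by all edges of $G$ with at least one endpoint in $Z$. This graph is connected. Its residual edges lie inside $Z$, and every residual edge of $G$ belongs to exactly one $G_Z$. We let the root of $Z$ compute the MST of $G_Z$.

\begin{algorithm}[Minimum spanning tree]\label{alg:mst}
After Algorithm~\ref{alg:st}, run steps (i)--(iii) in every fragment $Z$ in parallel, and then run step (iv).
\begin{enumerate}[label=(\roman*)]
\item Every vertex of $Z$ sends the keys of its edges in $F$ to its center. Every center sends a minimum spanning forest of the edges it received to the root.
\item The root starts with the edgeless forest on the vertices of $G_Z$. While there are several trees and one of them has at most $d$ vertices, it adds the lightest edge of $F\cap E(G_Z)$ that leaves this tree.
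\item While there are several trees, the root picks one, with vertex set $S$, and tells every vertex of $Z$ whether it lies in $S$. It finds the lightest residual edge of $G_Z$ that leaves $S$, if there is one, by binary search over keys. It adds the lighter of this edge and the lightest edge of $F\cap E(G_Z)$ that leaves $S$. If the added edge is residual, the root informs its endpoints.
\item Apply Proposition~\ref{prop:ghs} to $F$ together with the residual edges added in step (iii).
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:mst}
Algorithm~\ref{alg:mst} can be implemented with $O(n^{2-1/90}\log^3n)$ messages and rounds, and it outputs the MST of $G$.
\end{lemma}
\begin{proof}
\emph{Implementation.} Step (i) takes $O(nd+k^2n)$ messages, since each center forwards fewer than $n$ edges over $O(k)$ hops. Every vertex of $G_Z$ is incident to an edge of $F\cap E(G_Z)$, so the root learns all of these vertices. The lightest edge of $F\cap E(G_Z)$ across any cut is also the lightest across that cut among the edges received by some center. That center forwards it. So the root knows the lightest such edge across every cut, and step (ii) needs no communication.

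After step (ii), either one tree remains or all trees have more than $d$ vertices. Step (iii) therefore has fewer than $k$ iterations. In each, telling the vertices about $S$ takes $O(kn)$ messages over all fragments.

For the binary search, the root must decide whether a residual edge of $G_Z$ with key at most $w$ leaves $S$. It inspects $J=[0,w]$, except that each center sends two summaries: one for the part of its cluster in $S$, and one for the rest. This gives reports on $Z\cap S$ and on $Z\setminus S$. Since $Z$ has no outgoing residual edge, these are also reports in the subgraph of $H_J$ formed by its edges inside $Z$. By Theorem~\ref{thm:alarm} applied to that subgraph, the edge exists if and only if one of the two reports raises an alarm. So $L+1$ inspections find the lightest such edge or show that there is none.

Step (iv) runs on $O(nd)$ edges. Lemma~\ref{lem:cost} now gives the claimed number of messages, and the number of rounds is bounded in the same way.

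\emph{Correctness.} We claim that each edge added to the forest is the lightest edge of $G_Z$ leaving one of its trees. This is clear in step (iii). In step (ii), let $S$ be the vertex set of a tree with $|S|\le d$, and suppose that a residual edge of $G_Z$ leaves $S$ at $u\in S$. Then $u\in Z$, and $u$ selected $d$ lighter edges, all of which belong to $G_Z$. At most $d-1$ of them stay inside $S$. So the lightest edge leaving $S$ is in $F$, which proves the claim. By the cut property, the root computes the MST of $G_Z$.

A residual edge that is not added in step (iii) lies in some $G_Z$ but not in its MST. It is then the heaviest edge of a cycle, so it is not in the MST of $G$. The subgraph used in step (iv) therefore contains the MST of $G$, and step (iv) returns it.
\end{proof}

Lemmas~\ref{lem:clusters}, \ref{lem:cost}, and~\ref{lem:mst} prove Theorem~\ref{thm:mst}.

\subsection{Further Extensions}

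\paragraph{Coloring.}
We prove Result~\ref{res:color}. As in~\cite{PPPR21}, we split the vertices by hashing their identifiers, so that each vertex knows the classes of its neighbors for free. The hash function is fixed by the method of conditional expectations, as in~\cite{CPS20}. Selecting it by counting, and then coloring the few leftover vertices greedily using all their edges, follows the deterministic streaming algorithm of~\cite{ACS22}.

\begin{theorem}\label{thm:color}
There is a deterministic \KT{} \CONGEST{} algorithm that computes a $(\Delta+1)$-coloring of $G$ with $O(n^{2-1/90}\log^3n)$ messages and rounds.
\end{theorem}
\begin{proof}
Build a spanning tree by Theorem~\ref{thm:mst} and use it to compute $\Delta$. If $\Delta\le d$, pass a token along the tree. Each vertex in turn asks its neighbors for their colors and takes a free one. This costs $O(nd)$ messages.

Now let $\Delta>d$ and $q=\lfloor(\Delta+1)/k\rfloor$. Reserve $k$ disjoint palettes of $q$ colors each. A seed $(a,b)\in\F_P^2$ puts vertex $u$ in class $((au+b)\bmod P)\bmod(k+1)$. Call $u$ \emph{late} if it is in class $0$, or if it has at least $q$ neighbors in one of the classes $1,\dots,k$.

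For a uniform seed, the classes of different vertices are pairwise independent, and each class has probability at most $1/(k+1)+1/P$. The number of neighbors of $u$ in a given class thus has mean at most $\Delta/(k+1)+1=q-\Omega(\Delta/k^2)$ and variance at most $\Delta$. By Chebyshev's inequality and a union bound over the classes, $u$ is late with probability $O(1/k+k^5/\Delta)=O(1/k)$.

Given an interval of seeds, each vertex can count locally how many of them make it late. These counts can be summed along the tree with $O(n)$ messages. The root repeatedly halves the set of seeds, keeping the half with the smaller average number of late vertices. After $O(\log n)$ steps it has a seed with $O(n/k)$ late vertices, and it broadcasts this seed.

Pass a token along the tree twice. In the first pass, each vertex that is not late queries its fewer than $q$ neighbors in its own class. It takes a color that none of them has from the palette of that class. In the second pass, each late vertex queries all of its neighbors and takes any free color. The coloring is proper, and the two passes use $O(nq+\Delta n/k)=O(n^2/k)$ messages and $O(n)$ rounds.
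\end{proof}

\paragraph{Removing the exact knowledge of $n$.}
Our proofs use $n$ only as an upper bound on the number of vertices. If all vertices know the same bound $\hat n$ with $n\le\hat n=O(n)$, they can use $\hat n$ in place of $n$, after enlarging $N$ to at least $\hat n$. The asymptotic costs do not change.

\end{document}
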